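\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\eps{\varepsilon}
\def\RR{{\mathbb R}}

\begin{document}

\title{Large-time behaviour of\\ the thin film equation without slip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equation $u_t+(u^3u_{xxx})_x=0$ describes a viscous film that sticks to its substrate. It has no self-similar spreading solution of finite mass. We determine the behaviour as $t\to\infty$ of positive solutions on the line whose initial values have regular tails. After rescaling, each such solution converges to a single parabola. Its edges move by Tanner's law, with the initial tail in the role of the precursor film. The width grows like $(t/\log t)^{1/7}$ for algebraic tails, like $t^{1/8}$ for exponential tails, and like $t^{1/9}$ for Gaussian tails. All constants are explicit.
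\end{abstract}

\section{Introduction and description of the results}

The height $u(x,t)$ of a thin viscous layer that is driven over a flat solid by surface tension obeys
$$
u_t+(u^nu_{xxx})_x=0\,,
$$
where $n$ records how much the liquid can slip. For $0<n<3$ there is a self-similar source-type solution, which spreads like $t^{1/(n+4)}$~\cite{BPW}. For $n=1$ it is known to govern the large-time behaviour of general solutions~\cite{CU,CT}.

The classical {\em no-slip} condition of fluid mechanics leads to
\begin{equation}\label{eq:PDE}
u_t+(u^3u_{xxx})_x=0\,,\qquad x\in\RR\,,\ t>0\,.
\end{equation}
Here no source-type solution exists~\cite{BPW}, and the question arises what takes its place. We answer this question for positive initial values $u_0$ of finite mass $M$ and finite energy. Under a condition on the leading behaviour of $\log u_0$ at infinity, we prove that
\begin{itemize}
\item after rescaling, every strong solution converges to a single parabola;
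\item the width of the parabola grows like $(t/\log t)^{1/7}$ if $u_0\sim|x|^{-\beta}$, and like $t^{1/(7+\alpha)}$ if $u_0\sim e^{-\gamma|x|^\alpha}$;
\item the positions of both edges are given to leading order by explicit formulas, also when the two tails have different constants.
\end{itemize}
In particular, Eq.~\eqref{eq:PDE} has a universal profile but no universal spreading exponent. To our knowledge, neither the profile nor the rate was previously established for any positive solution of finite mass. We do not treat irregular tails, exponents $n>3$, or higher dimensions.

The rates agree with {\em Tanner's law}~\cite{dG,T,V}. This formal law says that a drop of height $H$ and contact angle $\theta$ advances over a film of thickness $h\ll H$ with speed
\begin{equation}\label{eq:Tanner}
V\approx \frac{\theta^3}{3\log (H/h)}\,.
\end{equation}
For $h=0$ it predicts no motion, which is the paradox of Huh and Scriven~\cite{HS}. Indeed, the support of a solution is constant in time when $n\ge4$~\cite{BBD}. Kn\"upfer, Roodenburg and Vel\'azquez~\cite{KRV} have recently used mass coordinates to prove the same for $n\ge3$, for limits of positive approximations. Spreading should therefore be studied for positive data. On the torus, Hilder and Jansen~\cite{HJ} have shown that such data remain positive; we will not need this result.

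Rigorous work on Tanner's law has concentrated on equations with slip. Giacomelli and Otto~\cite{GO} proved, up to constant factors, a logarithmically corrected $t^{1/7}$ law at intermediate times. Travelling waves are analyzed in~\cite{GGO}. The work closest to ours is that of Delgadino and Mellet~\cite{DM} on the limit of vanishing slip. Using a logarithmic entropy, they show that the total wetted length grows {\em at least} as fast as Tanner's law predicts. They obtain equality under two assumptions: that the limit is a single drop, and that the entropy dissipation converges without loss. Our Lemma~\ref{lem:lower} adapts their lower bound. Most of our effort goes into avoiding assumptions of this kind, and into controlling the unbounded tails.

To see that there is only one drop, we use that the entropy of Bernis and Friedman~\cite{BF} need not decrease in order to be useful. A bound on its growth already produces times where the dissipation is small and the $H^2$-norm is bounded, so that the limit has zero contact angle. This argument appears in Burchard, Chugunova and Stephens~\cite{BCS}, following Cheung and Chou~\cite{CC}. We apply it with a cutoff in the mass variable. It then forbids contact points in the interior of the mass distribution, and leaves the two outer edges free.

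For the upper bound on the speed, we locate the front at height $s$ by a Legendre transform of the mass distribution. A pointwise estimate on the slope gives the exact amount of energy that is dissipated when the fronts at all heights advance together. This amount uses up all the energy that the spreading parabola releases, and so the lower bound must be an equality.

\bigskip
{\bf Outline of the paper.} \ Throughout, $u_0\in H^1(\RR)\cap L^1(\RR)$ is strictly positive, has mass $M$, and satisfies
\begin{equation}\label{eq:tails}
\lim_{r\to\infty}\frac1{L(r)}\log\frac1{r\,u_0(\pm r)}=\gamma_\pm\in(0,\infty)\,.
\end{equation}
Here $L$ is positive and continuous, $L(r)/\log r$ is nondecreasing for large $r$, and there is an $\alpha\ge0$ such that $L(kr)/L(r)\to k^\alpha$ as $r\to\infty$ for every $k>0$. The main examples are $L(r)=\log r$ and $L(r)=r^\alpha$.

Section~\ref{sec:strong} defines strong solutions, shows that they exist, and turns the limit $t\to\infty$ into a singular limit $\eps\to0$. No uniqueness is assumed. Section~\ref{sec:bounds} contains local estimates that are uniform in $\eps$. In Section~\ref{sec:fronts} we bound the speed of the fronts, and show that very little mass runs ahead of them. Section~\ref{sec:parabola} identifies the profile. The spreading law is derived in Section~\ref{sec:rate}, which ends with the main result, Theorem~\ref{thm:main}.

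\section{Strong solutions}
\label{sec:strong}

Let $m(x,t)=\int_{-\infty}^xu(y,t)\,dy$. Smooth positive solutions of Eq.~\eqref{eq:PDE} satisfy the two entropy balances~\cite{BBD,BF,BP}
\begin{equation}\label{eq:balance}
\partial_tG_i(u)+u^iu_{xx}^2=\partial_xJ_i\,,\qquad i=0,1\,,
\end{equation}
where
\begin{align*}
G_0(u)&=\tfrac1{2u}\,, & J_0&=\tfrac12uu_{xxx}+u_xu_{xx}\,,\\
G_1(u)&=-\log u\,, & J_1&=u^2u_{xxx}+uu_xu_{xx}-\tfrac13u_x^3\,.
\end{align*}

\begin{definition}{\em A continuous function $u\ge0$ on $\RR\times[0,\infty)$ with $u(\cdot,0)=u_0$ is a {\em strong solution} if the following conditions hold.
\begin{itemize}
\item $u(\cdot,t)$ has mass $M$ and is bounded in $H^1(\RR)$. The function $u$ is smooth on $\{u>0,t>0\}$, and almost every $t>0$ is {\em regular}, in the sense that $u(\cdot,t)>0$ on $\RR$.
\item $u^3u_{xxx}^2$ is integrable, $u_{xx}^2$ and $1/u$ are locally integrable on $\RR\times[0,\infty)$, and $m_t+u^3u_{xxx}=0$ in the sense of distributions.
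\item If $t_1$ is regular, $t_2>t_1$, and $0\le\psi\in C_c^\infty(\RR)$, then
\begin{equation}\label{eq:energy}
\Bigl[\frac12\int\psi u_x^2\Bigr]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\psi u^3u_{xxx}^2
\le-\int_{t_1}^{t_2}\!\!\int u^3u_{xxx}(2\psi'u_{xx}+\psi''u_x)\,.
\end{equation}
\item If $t_1$ is regular or zero, $t_2>t_1$, and $\phi=\Phi(x,m(x,t))$ with $0\le\Phi\in C_c^\infty(\RR\times[0,M])$, then for $i=0,1$
\begin{equation}\label{eq:entropy}
\Bigl[\int\phi\, G_i(u)\Bigr]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\phi\, u^iu_{xx}^2
\le\int_{t_1}^{t_2}\!\!\int\bigl(\phi_tG_i(u)-\phi_xJ_i\bigr)\,.
\end{equation}
\end{itemize}}
\end{definition}

Every positive classical solution with constant mass, bounded energy and finite total dissipation is a strong solution, with equality in \eqref{eq:energy} and \eqref{eq:entropy}. The usual approximation always provides a strong solution.

\begin{lemma}[Existence.]\label{lem:exist}
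There is a strong solution with initial value $u_0$.
\end{lemma}

\begin{proof}
Let $\delta=1/k$ and $f(s)=s^4/(s+\delta)$. Consider $u_t+(f(u)u_{xxx})_x=0$ on $(-k,k)$, with $u_x=u_{xxx}=0$ at the endpoints and initial value $u_0$. By \cite[Theorem 4.1 and Section 6]{BF}, this problem has a global positive solution $u_k$ that is smooth for $t>0$, conserves mass, and satisfies $\frac12\int u_{k,x}^2+\iint f(u_k)u_{k,xxx}^2\le\frac12\int u_{0,x}^2$. As in \cite{BF}, the $u_k$ are uniformly bounded and H\"older continuous. A subsequence converges locally uniformly to some $u$, and smoothly on $\{u>0,t>0\}$.

Put $m_k=\int_{-\infty}^{-k}u_0+\int_{-k}^xu_k$. Then $\partial_tm_k=-f(u_k)u_{k,xxx}$ is bounded in $L^2$. Any limit of $m_k(\cdot,t)$ is therefore a primitive of $u(\cdot,t)$ that differs from $m(\cdot,0)$ by a function in $L^2(\RR)$. This shows that $u$ has mass $M$ and that $m_k\to m$.

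Eq.~\eqref{eq:balance} holds for $u_k$ if $G_0,G_1$ are replaced by $g_0=\frac1{2u}+\frac\delta{6u^2}$ and $g_1=-\log u+\frac\delta{2u}$, and the first term of $J_i$ by $-g_i'fu_{xxx}$. Test the case $i=0$ with $\zeta^2$, where $\zeta\in C_c^\infty(\RR)$. Since $(g_0')^2f\le Cg_0$, Schwarz' inequality bounds $\sup_t\int\zeta^2g_0(u_k)$ and $\iint\zeta^2u_{k,xx}^2$ on finite time intervals. So for almost every $t$ we have $u(\cdot,t)\in H^2_{loc}$ and $1/u(\cdot,t)\in L^1_{loc}$. Such a time is regular, because a nonnegative $H^2$-function is $O(|x-x_0|^{3/2})$ near a zero $x_0$.

It remains to pass to the limit in the identities that correspond to \eqref{eq:energy} and \eqref{eq:entropy}. The terms at time $t_1$ converge, and the other terms on the left are lower semicontinuous. On the right of \eqref{eq:energy}, the convergence is smooth on $\{u>h\}$, and $\{u\le h\}$ contributes $O(h^{3/2})$. On the right of \eqref{eq:entropy}, $u_{k,xx}$ and $f^{1/2}u_{k,xxx}$ converge weakly in $L^2_{loc}$. The functions $u_{k,x}$ converge almost everywhere and are bounded in $L^6_{loc}$. Finally, $g_if^{1/2}$ and $g_i'f^{1/2}$ converge strongly in $L^2_{loc}$, because they converge locally uniformly at each regular time and are bounded in $L^2_{loc}(\RR)$ on finite time intervals.
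\end{proof}

Fix a strong solution $u$. For large $R$, set
\begin{equation}\label{eq:scaling}
\eps=\frac1{L(R)}\,,\qquad u^\eps(x,t)=\frac RM\,u\Bigl(Rx,\frac{R^7L(R)}{M^3}\,t\Bigr)\,.
\end{equation}
Then $u^\eps$ has mass one and solves $\eps u_t+(u^3u_{xxx})_x=0$. It satisfies $\eps m_t=-u^3u_{xxx}$, as well as \eqref{eq:energy} and \eqref{eq:entropy} with a factor $\eps$ in front of the square brackets and of $\phi_t$.

Until the proof of Theorem~\ref{thm:main} we write $u$ for $u^\eps$. All statements are meant for small $\eps$, and constants $C$ do not depend on $\eps$. The tail masses are
$$
\mu_+(x,t)=1-m(x,t)\,,\qquad\mu_-(x,t)=m(-x,t)\,.
$$
They are continuous, since $u$ is continuous and has constant mass. We write $\gamma(x)=\gamma_\pm|x|^\alpha$ for $\pm x>0$. Statements about the left tail follow from those about the right tail by reflection.

\begin{lemma}[Rescaled initial values.]\label{lem:initial}
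As $\eps\to0$, we have $-\eps\log u(x,0)\to\gamma(x)$ for $x\ne0$. For each $b>0$,
$$
\sup_{0\le\pm x\le b}\bigl(-\eps\log u(x,0)\bigr)\le\gamma(\pm b)+o(1)\,,\qquad
\eps\log\mu_\pm(b,0)\le-\gamma(\pm b)+o(1)\,.
$$
For each $\delta>0$, $u(\cdot,0)\ge1$ on an interval that contains $0$ and the set $\{\delta\le m(\cdot,0)\le1-\delta\}$.
\end{lemma}

\begin{proof}
For fixed $r_0$ we have $u(x,0)\ge cR$ on $|x|\le r_0/R$. This gives the last claim. The claims about $\log u(x,0)$ follow from this bound, Eq.~\eqref{eq:tails}, and the monotonicity of $L$. Let $0<\gamma'<\gamma_+$, let $r$ be large, and set $k=\gamma'L(r)/\log r$, which is bounded away from zero. Then $yu_0(y)\le e^{-\gamma'L(y)}\le y^{-k}$ for $y\ge r$. Hence $\int_r^\infty u_0\le k^{-1}e^{-\gamma'L(r)}$, and we take $r=Rb$.
\end{proof}

\section{Energy and entropy bounds}
\label{sec:bounds}

The initial energy of the rescaled solution diverges as $\eps\to0$. We recover a bound from the logarithmic entropy, using local estimates in the spirit of \cite{B,HSh}. Set
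$$
\lambda_0=\tfrac13\min\gamma(\pm\tfrac12)\,,\qquad\eta_0=e^{-\lambda_0/(2\eps)}\,.
$$
Let $\tau=\tau(\eps)\in(0,1]$ be the largest time such that $\mu_+(1,t)+\mu_-(1,t)\le\eta_0$ on $[0,\tau]$. Lemma~\ref{lem:confine} will show that $\tau$ is bounded away from zero. A {\em cutoff} is a smooth function with values in $[0,1]$. Fix a cutoff $\chi\in C_c^\infty(-3,3)$ with $\chi=1$ on $[-2,2]$, and define
$$
E(t)=\frac12\int\chi^{12}u_x^2\,,\quad
D(t)=\frac1\eps\int_{-2}^2u^3u_{xxx}^2\,,\quad
A(t)=\int\chi(\tfrac x2)^8\,uu_{xx}^2\,.
$$

\begin{lemma}[Interpolation.]\label{lem:interp}
Let $\xi$ be a compactly supported cutoff, and let $v>0$ be smooth, with mass at most $\eta\le1$ on the support of $\xi$. Set $a=\int\xi^8vv_{xx}^2$. Then, with $C=C(\xi)$,
\begin{gather}
\int\xi^7\bigl(v|v_xv_{xx}|+|v_x|^3\bigr)+\xi^6\bigl(v^2|v_{xx}|+vv_x^2\bigr)\le C\eta^{1/4}(1+a)\,,\label{eq:int1}\\
\Bigl(\int\xi^8v_x^2\Bigr)^2\le C\eta(1+a)\,,\label{eq:int2}\\
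\sup\,(\xi^4v)^3\le C\eta\int\xi^{12}v_x^2+C\eta^3\,.\label{eq:int3}
\end{gather}
\end{lemma}

\begin{proof}
Let $b=\int\xi^6vv_x^2$ and $c=\int\xi^4v^3$. By Schwarz' inequality, $\int\xi^7v|v_xv_{xx}|\le(ab)^{1/2}$ and $\int\xi^6v^2|v_{xx}|\le(ac)^{1/2}$. Integration by parts gives
\begin{equation}\label{eq:parts}
b\le(ac)^{1/2}+Cc\,,\qquad\int\xi^7|v_x|^3\le2(ab)^{1/2}+Cb\,,
\end{equation}
and $\int\xi^8v_x^2\le(\eta a)^{1/2}+C(\eta c)^{1/2}$. Integrating the derivative of $\xi^3v^{3/2}$, we find $\sup\xi^6v^3\le C(b+c)\le C(a+c)$. Thus $c\le\eta\sup\xi^4v^2\le C\eta(a+c)^{2/3}$. It follows that $c\le C\eta(1+a)$ and $b\le C\eta^{1/2}(1+a)$, which proves \eqref{eq:int1} and \eqref{eq:int2}. For $S=\sup\xi^4v$, integrating the derivative of $\xi^6v^{3/2}$ gives $S^{3/2}\le C(\eta\int\xi^{12}v_x^2)^{1/2}+C\eta S^{1/2}$, and \eqref{eq:int3} follows.
\end{proof}

We record two consequences for regular times $t\le\tau$. With $\xi=\chi(\cdot/2)$ and $\eta=1$,
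\begin{equation}\label{eq:box}
\int_{-4}^4uu_x^2+\Bigl(\int_{-4}^4u_x^2\Bigr)^2+\sup_{[-4,4]}u^6\le C(1+A)\,.
\end{equation}
Next, let $\zeta$ be $\chi$ or $\chi(\cdot/2)$. Integrate the first term of $J_1$ by parts, and apply \eqref{eq:int1} with a cutoff $\xi\le\zeta$ that vanishes on $[-1,1]$ and equals $\zeta$ for $|x|\ge2$. This gives
\begin{equation}\label{eq:flux}
\Bigl|\int_{\{\pm x>0\}}(\zeta^8)'J_1\,dx\Bigr|\le C\eta_0^{1/4}(1+A)\,.
\end{equation}

\begin{lemma}[Entropy bounds.]\label{lem:entropy}
We have $\int_0^\tau A\,dt\le C$. If $\phi=(\zeta(x)B(m))^4$ with cutoffs $\zeta\in C_c^\infty(-4,4)$ and $B$, then
$$
\int_0^\tau\!\!\int\phi\,u_{xx}^2\le C(\zeta,B)+\eps\int\frac{\phi(x,0)}{u(x,0)}\,dx\,.
$$
\end{lemma}

\begin{proof}
Use \eqref{eq:entropy} with $i=1$ and weight $\chi(x/2)^8$. Since $\log u\le u$, Lemma~\ref{lem:initial} and \eqref{eq:flux} give $\int_0^\tau A\le C+C\eta_0^{1/4}\int_0^\tau(1+A)$. This proves the first claim.

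For the second, take $i=0$. We have $\eps\phi_t=-\Phi_mu^3u_{xxx}$ and $\phi_x=\Phi_x+u\Phi_m$. After an integration by parts, the spatial integral on the right of \eqref{eq:entropy} becomes
$$
\int\Bigl(\bigl(\Phi_mu^2+\tfrac12\Phi_xu\bigr)_x-\phi_xu_x\Bigr)u_{xx}\,.
$$
The first and second derivatives of $\Phi$ are bounded by $C\Phi^{1/2}$. So this integral is at most
$$
\frac12\int\phi u_{xx}^2+C\int_{-4}^4(1+u)^2(u_x^2+u^2+u^4)\,,
$$
and the last term is bounded by $C(1+A)$ in view of \eqref{eq:box}.
\end{proof}

\begin{lemma}[Local energy bound.]\label{lem:energy}
Let $\zeta\in C_c^\infty(-4,4)$ be a cutoff that equals one on an interval $I$. Set $E_\zeta=\frac12\int\zeta^{12}u_x^2$ and $D_I=\frac1\eps\int_Iu^3u_{xxx}^2$. Suppose that up to a time $\bar t\le\tau$, the mass of $u$ in a fixed neighbourhood of ${\rm supp}\,\zeta'$ is at most $\eta\le\eps^4$. Then for regular $t_1$ and $t_1<t_2\le\bar t$,
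\begin{equation}\label{eq:almost}
E_\zeta(t_2)+\int_{t_1}^{t_2}D_I\le(1+2\eps)E_\zeta(t_1)+C\eps^{-5}\eta^2\,.
\end{equation}
If, in addition, the mass on ${\rm supp}\,\zeta$ is at most $\eta'\in[\eta,1]$, then
\begin{equation}\label{eq:smoothing}
E_\zeta(t)+\int_t^{\bar t}D_I\le C(\eta'/t)^{1/2}\,,\qquad0<t\le\bar t\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar E=\sup_{[t_1,\bar t\,]}E_\zeta$. By \eqref{eq:int3}, $\zeta^8u^2\le C((\eta\bar E)^{2/3}+\eta^2)$ on ${\rm supp}\,\zeta'$ during this time. In \eqref{eq:energy} with $\psi=\zeta^{12}$, the integrand on the right is supported on that set. It is at most $\psi u^3u_{xxx}^2+C\zeta^8u^3(u_{xx}^2+u_x^2)$. By \eqref{eq:box} and Lemma~\ref{lem:entropy},
\begin{align*}
E_\zeta(t_2)+\int_{t_1}^{t_2}D_I&\le E_\zeta(t_1)+\frac C\eps\bigl((\eta\bar E)^{2/3}+\eta^2\bigr)\\
&\le E_\zeta(t_1)+\eps\bar E+C\eps^{-5}\eta^2\,.
\end{align*}
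Taking the supremum over $t_2$ bounds $\bar E$, and \eqref{eq:almost} follows. By \eqref{eq:int2}, $\int_0^{\bar t}E_\zeta^2\le C\eta'$. So there is a regular $t_1<t$ with $E_\zeta(t_1)\le C(\eta'/t)^{1/2}$, which gives \eqref{eq:smoothing}.
\end{proof}

Take $\zeta=\chi$, $\eta=\eta_0$ and $\eta'=1$. With H\"older's inequality on dyadic time intervals, we obtain
\begin{equation}\label{eq:ED}
E(t)+\int_t^\tau D\le Ct^{-1/2}\,,\qquad\int_0^tD^{3/5}\le Ct^{1/10}\,,\qquad0<t\le\tau\,.
\end{equation}

\section{Motion of the fronts}
\label{sec:fronts}

We call $\lambda=\eps\log(1/u)$ the {\em depth} of a point on the graph of $u$. At a regular time, let $D_+$ and $D_-$ be the contributions to $D$ from $\{u_x<0\}$ and $\{u_x>0\}$, respectively. By the area formula, $D_+=\int_\RR d(\lambda)\,d\lambda$, where
$$
d(\lambda)=\sum\frac{u^4u_{xxx}^2}{\eps^2|u_x|}
$$
and the sum extends over the points of $(-2,2)$ that have depth $\lambda$ and $u_x<0$.

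In the next two lemmas, we fix $b\in(0,1]$ and depths $0<\lambda_1<\Lambda$ with $\Lambda>\gamma(b)$. We set
$$
F(\lambda,t)=\frac52\int_\lambda^\Lambda d(\lambda')^{1/2}\,d\lambda'\,,\qquad\lambda\le\Lambda\,.
$$
The entropy forces the slope to be negligible at depth $\Lambda$. Above that level, it can grow only at the expense of dissipation.

\begin{lemma}[Slope estimate.]\label{lem:slope}
There are functions $q=q^\eps\ge0$ with $\int_0^\tau q\,dt\to0$ such that the following holds. Let $t\le\tau$ be regular, and let $x\in(-1,b)$ be a point of depth $\lambda\in[\lambda_1,\Lambda]$ where $u_x<0$ and $m\ge\frac23$. Then
$$
|u_x|^{5/2}\le F(\lambda,t)+C\bigl(q^{5/6}+(\eps D)^{1/2}\bigr)\,.
$$
\end{lemma}

\begin{proof}
Choose $\delta\in(0,\frac13)$ with $\gamma(b+3\delta)<\Lambda$. Take cutoffs $\zeta\in C_c^\infty(-2,b+3\delta)$ with $\zeta=1$ on $[-1,b+2\delta]$, and $B$ with $B=0$ on $[0,\frac13]$ and $B=1$ on $[\frac23,1]$. Set
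$$
Q=\int(\zeta B(m))^4u_{xx}^2\,,\qquad q=e^{-\Lambda/\eps}Q+\eps\,.
$$
Then $\int_0^\tau q\to0$ by Lemmas~\ref{lem:initial} and~\ref{lem:entropy}. Write $s=u(x)$ and $p=|u_x(x)|$.

Let $x_1\ge x$ be the first point where $|u_x|\le s/\delta$ or $u=e^{-\Lambda/\eps}$. Since $u$ is positive, $x_1\le x+\delta$. We claim that $p_1=|u_x(x_1)|$ satisfies $p_1^3\le Cq$. This is clear if $p_1\le2s/\delta$. Otherwise $u(x_1)=e^{-\Lambda/\eps}$, and $h=2u(x_1)/p_1\le\delta$. Taylor's formula gives
$$
0<u(x_1+h)\le-u(x_1)+(h^3Q/3)^{1/2}\,,
$$
so that $p_1^3\le\frac83u(x_1)Q$, as claimed.

Let $x_0$ be the largest point in $[-2,x]$ where $u_{xx}\le0$. If there is none, then $u(y)\ge p(x-y)$ on $[-2,-1]$. In that case $p\le2\eta_0$ and we are done. Otherwise, $u_x<0$ on $[x_0,x_1]$. Define $P\ge0$ on this interval by
$$
P^2=\bigl(u_x^2-2u(u_{xx})_+\bigr)_+\,.
$$
The function $P^2$ is Lipschitz, and $P\le|u_x|$. Almost everywhere on $\{u_{xx}\le0\}$ we have $(P^2)_x=2u_xu_{xx}\ge0$. On $\{u_{xx}>0,P>0\}$ we have $(P^2)_x=-2uu_{xxx}$. Therefore
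$$
-(P^{5/2})_x\le\tfrac52|u_x|^{1/2}u|u_{xxx}|\qquad\text{a.e.}
$$
Integrate from $y\in[x_0,x]$ to $x_1$, and substitute $d\lambda'=\eps|u_x|\,dx/u$. With Schwarz' inequality on the part between $y$ and $x$, we obtain
\begin{equation}\label{eq:P}
P(y)^{5/2}\le p_1^{5/2}+F(\lambda,t)+\frac52\Bigl(\eps D\log\frac{u(y)}s\Bigr)^{1/2}\,.
\end{equation}

To pass from $P$ to $p$, we integrate the identity $(u_x^2/u)_x=(u_x^2-2uu_{xx})(1/u)_x$ over $[x_0,x]$. Since $P(x_0)=|u_x(x_0)|$,
$$
p^2\le\frac s{u(x_0)}P(x_0)^2+\int_{x_0}^xP^2\,\Bigl(\frac su\Bigr)_y\,dy=:\int P^2\,d\pi\,.
$$
Here $\pi$ is a probability measure on $[x_0,x]$, and $\int\log(u/s)\,d\pi\le\int_0^1\log(1/z)\,dz=1$. By Jensen's inequality $p^{5/2}\le\int P^{5/2}d\pi$, and \eqref{eq:P} yields the claim.
\end{proof}

The position of the right front at depth $\lambda$, truncated at $b$, is defined by
$$
K_\lambda(t)=\min\Bigl\{b,\ \min_{x\ge-1}\bigl(x+e^{\lambda/\eps}\mu_+(x,t)\bigr)\Bigr\}\,.
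$$
It is continuous in $t$ and nondecreasing in $\lambda$. The minimization selects one front at each depth, however often $u$ crosses that level.

\begin{lemma}[Speed of the fronts.]\label{lem:speed}
For $\lambda\in[\lambda_1,\Lambda]$, $K_\lambda$ is locally Lipschitz on $(0,\tau]$. Uniformly in $\lambda\in[\lambda_1,\Lambda]$ and $0\le t_1<t_2\le\tau$,
$$
\int_\lambda^\Lambda\!\!\int_{t_1}^{t_2}|\partial_tK_{\lambda'}|\,dt\,d\lambda'\le\frac13\int_{t_1}^{t_2}F(\lambda,t)^{6/5}\,dt+o(1)\,.
$$
\end{lemma}

\begin{proof}
Let $s=e^{-\lambda/\eps}$, suppose that $K_\lambda(t)<b$, and let $x$ be a minimizer. Then $x<b$ and $\mu_+(x,t)\le2s$. In particular, $x>-1$ and $m(x,t)\ge\frac23$. Minimality gives $u(x,t)=s$ and $u_x(x,t)\le0$. For all $t'$,
$$
K_\lambda(t')\le K_\lambda(t)+s^{-1}\bigl(\mu_+(x,t')-\mu_+(x,t)\bigr)\,.
$$
Near the set $\{u=s,\ |x|\le1,\ t>0\}$ the function $\mu_+$ is smooth, and $\eps\partial_t\mu_+=u^3u_{xxx}$. Since also $K_\lambda\le b$, it follows that $K_\lambda$ is locally Lipschitz. Where it is differentiable, its derivative equals $\eps^{-1}u^2u_{xxx}(x,t)$ if $K_\lambda<b$, and zero otherwise.

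By Sard's theorem, $u_x(x,t)<0$ for almost every $(\lambda,t)$. Then $|\partial_tK_\lambda|^2\le d(\lambda)|u_x|$, and Lemma~\ref{lem:slope} gives
$$
|\partial_tK_\lambda|\le d^{1/2}F^{1/5}+Cd^{1/2}\bigl(q^{1/6}+(\eps D)^{1/10}\bigr)\,.
$$
The first term equals $-\frac13\partial_\lambda F^{6/5}$. The integral of the second is at most
$$
C\Bigl(\int_0^\tau D^{3/5}\Bigr)^{5/6}\Bigl(\int_0^\tau q\Bigr)^{1/6}+C\eps^{1/10}\int_0^\tau D^{3/5}\,,
$$
which tends to zero by \eqref{eq:ED}.
\end{proof}

\begin{lemma}[Confinement.]\label{lem:confine}
Let $b\in(0,1]$ and $\lambda(b)=\frac13\min\gamma(\pm\frac b2)$. There is a time $t(b)\in(0,1)$, independent of $\eps$, such that $\mu_\pm(b,t)\le2e^{-\lambda(b)/\eps}$ for $t\le\min\{t(b),\tau\}$. In particular, $\tau\ge t_*:=t(1)$.
\end{lemma}

\begin{proof}
Take $\lambda_1=\lambda(b)$ and any $\Lambda>\gamma(b)$. By Lemma~\ref{lem:initial}, $K_\lambda(0)\le\frac b2+o(1)$ uniformly for $\lambda\le2\lambda_1$. Since $F(\lambda_1,t)^2\le CD$, Lemma~\ref{lem:speed} and \eqref{eq:ED} give
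$$
K_{\lambda_1}(t)\le\frac1{\lambda_1}\int_{\lambda_1}^{2\lambda_1}K_\lambda(t)\,d\lambda\le\frac b2+Ct^{1/10}+o(1)\,.
$$
This is less than $b$ for small $t$, and then $\mu_+(b,t)\le2e^{-\lambda_1/\eps}$. For $b=1$, the mass outside $[-1,1]$ is at most $4\eta_0^2<\eta_0$. This rules out $\tau<t_*$.
\end{proof}

Given a sequence $\eps\to0$, we define for $0<t\le t_*$ and $x>0$
\begin{align*}
\kappa_\pm(x,t)&=\liminf_{\eps\to0}\Bigl(-\eps\log\sup_{t'\le t}\mu_\pm(x,t')\Bigr)\,,\\
\rho_\pm(t)&=\inf\{x>0\mid\kappa_\pm(x,t)>0\}\,.
\end{align*}
Thus the mass at a positive distance from $[-\rho_-(t),\rho_+(t)]$ stays exponentially small up to time $t$. The functions $\rho_\pm$ are nondecreasing. By Lemma~\ref{lem:confine}, they are bounded by one and tend to zero as $t\to0$. Beyond them, the tail mass does not grow on the logarithmic scale.

\begin{lemma}[Persistence of the tails.]\label{lem:tails}
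If $\rho_\pm(t)<x<4$, then $\kappa_\pm(x,t)\ge\gamma(\pm x)$.
\end{lemma}

\begin{proof}
Let $0<y<y'<4$ and $0<c<\kappa_+(y,t)$, and set $\eta=e^{-c/\eps}$. Take a cutoff $\zeta\in C_c^\infty(y,y')$ that equals one on an interval $I$. By \eqref{eq:smoothing} with $\eta'=\eta$, and by \eqref{eq:int3}, we have for $0<\sigma\le t$
$$
\int_\sigma^tD_I\le C(\eta/\sigma)^{1/2}\,,\qquad
\int_Iu(\cdot,\sigma)^3\le\eta\sup_Iu(\cdot,\sigma)^2\le C\eta^2\sigma^{-1/3}\,.
$$
Average $\eps\partial_t\mu_+=u^3u_{xxx}$ over $I$, and use Schwarz' inequality on the time intervals $[\sigma_k,2\sigma_k]$, where $\sigma_k=2^{-k}t$. This gives
\begin{align*}
\sup_{t'\le t}\mu_+(y',t')&\le\mu_+(y,0)+C\eps^{-1/2}\sum_{k\ge1}\sigma_k^{1/2}\Bigl(\frac\eta{\sigma_k}\Bigr)^{1/4}\eta\,\sigma_k^{-1/6}\\
&\le\mu_+(y,0)+C\eps^{-1/2}\eta^{5/4}\,.
\end{align*}
By Lemma~\ref{lem:initial}, $\kappa_+(y',t)\ge\min\{\gamma(y),\frac54\kappa_+(y,t)\}$. Starting from any $y\in(\rho_+(t),x)$, finitely many such steps give $\kappa_+(x,t)\ge\gamma(y)$. Now let $y\to x$.
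\end{proof}

\section{Convergence to a parabola}
\label{sec:parabola}

Take any sequence $\eps\to0$. Let ${\cal T}$ be the set of times in $(0,t_*)$ that are regular for every member of the sequence; it has full measure. By \eqref{eq:ED} and Helly's theorem, we can pass to a subsequence along which $\sup_{[t,t_*]}E$ converges for every $t\in(0,t_*)$ to a nonincreasing function $E^0(t)$. We may also assume that $D_\pm\,dt$ converge weakly to Radon measures $\nu_\pm$ on $(0,t_*)$. By \eqref{eq:almost}, $E(t)\to E^0(t)$ on ${\cal T}$, and
\begin{equation}\label{eq:limit-energy}
(\nu_++\nu_-)\bigl((t_1,t_2)\bigr)\le E^0(t_1)-E^0(t_2)\qquad\text{for } t_1<t_2\text{ in }{\cal T}\,.
\end{equation}
From now on, $\kappa_\pm$ and $\rho_\pm$ refer to this subsequence.

For $j\ge3$, let $B_j\in C_c^\infty(0,1)$ be a cutoff that equals one on $[\frac1j,1-\frac1j]$, and set $Q_j=\int(\chi B_j(m))^4u_{xx}^2$. These weights do not see the tails. By Lemmas~\ref{lem:initial} and~\ref{lem:entropy}, each $Q_j$ is bounded in $L^1(0,t_*)$. For suitable constants $c_j>0$, the function
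$$
N=A+D+\sum_jc_jQ_j
$$
is therefore bounded in $L^1(t_1,t_*)$ for every $t_1>0$.

\begin{lemma}[A single drop.]\label{lem:drop}
Let $t\in{\cal T}$, and suppose that $N(t)$ is bounded along a subsequence. Along a further subsequence, $u(\cdot,t)$ converges to a parabola
$$
v(x)=6w^{-3}(x-a)_+(a+w-x)_+\,,
$$
uniformly on $[-4,4]$ and in $C^2_{loc}(\{v>0\})$. Moreover, $w\le\rho_+(t)+\rho_-(t)$ and $E^0(t)=6w^{-3}$.
\end{lemma}

\begin{proof}
By \eqref{eq:box}, a subsequence converges uniformly on $[-4,4]$ to some $v\ge0$. It has mass one and is supported in $[-\rho_-(t),\rho_+(t)]$. Since $\int_{-2}^2u^3u_{xxx}^2=\eps D\to0$, the convergence holds in $C^2_{loc}(\{v>0\})$, and $v_{xxx}=0$ there. So on each component of $\{v>0\}$, $v$ is a quadratic polynomial with nonzero slope at both endpoints.

Suppose that there are two components. Then one of them has an endpoint $x_0$ with $0<\int_{-\infty}^{x_0}v<1$. For some $j$, we have $\chi B_j(m)=1$ on a fixed neighbourhood of $x_0$ once $\eps$ is small. The bound on $Q_j$ shows that $v$ is of class $H^2$ there. Since $v\ge0$, this forces $v_x(x_0)=0$, a contradiction. Hence $v$ has the stated form.

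The energy of $v$ is $6w^{-3}$. No energy is lost in the limit, because for $0<h<1$
$$
\int_{\{u<h\}}\chi^{12}u_x^2=-\int\min\{u,h\}\,(\chi^{12}u_x)_x\le Ch^{1/2}(1+A)^{1/2}\,.
$$
This proves that $E^0(t)=6w^{-3}$.
\end{proof}

By Fatou's lemma, Lemma~\ref{lem:drop} applies at almost every time. The width and the contact angle of the drop are therefore given by
\begin{equation}\label{eq:width}
w(t)=\Bigl(\frac6{E^0(t)}\Bigr)^{1/3}\,,\qquad\theta(t)=\frac6{w(t)^2}\,,
\qquad\text{and}\quad w\le\rho_++\rho_-\ \text{ a.e.}
\end{equation}

\section{Rate of spreading}
\label{sec:rate}

We first show that each front moves at least as far as Eq.~\eqref{eq:Tanner} predicts. A cutoff in the mass variable separates the two fronts.

\begin{lemma}[Lower bound on the spreading.]\label{lem:lower}
For $0<t<t_*$,
$$
Y_\pm(t):=\frac{\gamma_\pm}{1+\alpha}\,\rho_\pm(t)^{1+\alpha}-\frac13\int_0^t\theta^3\ \ge\ 0\,.
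$$
In particular, $\rho_\pm(t)>0$.
\end{lemma}

\begin{proof}
Let $B$ be a cutoff with $B=0$ on $[0,\frac13]$ and $B=1$ on $[\frac23,1]$, and set $\phi=\chi^8B(m)$. We claim that for every $t<t_*$,
\begin{equation}\label{eq:log}
\eps\int\phi\log u(\cdot,t)\le-\int_{\rho_+(t)}^\infty\chi^8\gamma+o(1)\,.
\end{equation}
Indeed, on an interval $I=[x,x']\subset(\rho_+(t),3]$ we have $\phi=\chi^8$ for small $\eps$. Jensen's inequality and Lemma~\ref{lem:tails} give $\eps\int_I\chi^8\log u\le-\gamma(x)\int_I\chi^8+o(1)$. Sum over a fine partition, and use $\log u\le u$ on the remaining set.

The mirror image of \eqref{eq:log} holds for $\chi^8-\phi$. By \eqref{eq:entropy}, \eqref{eq:flux} and Lemma~\ref{lem:initial}, we also have $\eps\int\chi^8\log u(\cdot,t_1)\ge-\int\chi^8\gamma-o(1)$. For $t_1\in{\cal T}$ with $t_1<t$, these three bounds combine to
\begin{equation}\label{eq:budget}
\eps\Bigl[\int\phi\log u\Bigr]_{t_1}^t\le\int_{-\rho_-(t_1)}^{\rho_+(t)}\gamma+o(1)\,.
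\end{equation}

By \eqref{eq:entropy} and \eqref{eq:flux}, the left side of \eqref{eq:budget} is at least $\int_{t_1}^t\Pi-o(1)$, where
$$
\Pi=\int\phi\,uu_{xx}^2+\int B'(m)\,u\,\Bigl\{(1-\log u)u^2u_{xxx}+uu_xu_{xx}-\tfrac13u_x^3\Bigr\}\,.
$$
The second integrand is supported in $[-1,1]$. For times in $[t_1,t_*]$, $u$ is bounded in $H^1(-2,2)$ by \eqref{eq:ED}. Hence the first term in braces has $L^1(-1,1)$-norm at most $C(\eps D)^{1/2}$. By \eqref{eq:parts}, the other two have norm at most $C(1+A)^{1/2}$. For every $\delta>0$, it follows that
$$
\Pi+\delta N\ge\tfrac\delta2N-C(\delta,t_1)\,.
$$

Fix a time in ${\cal T}\cap[t_1,t]$ and a subsequence along which $\Pi+\delta N$ tends to its lower limit. If that limit is finite, then $N$ is bounded and Lemma~\ref{lem:drop} applies. The set $\{u<h\}$ contributes $O(h)$ to the second integral in $\Pi$, so this integral converges. Let $m_v$ be the mass distribution of $v$, and let $J=vv_xv_{xx}-\frac13v_x^3$, so that $J_x=vv_{xx}^2$ on $\{v>0\}$. Then
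$$
\liminf\Pi\ge\int_{\{v>0\}}\bigl(B(m_v)J\bigr)_x\,dx=\frac{\theta^3}3\,.
$$
Thus $\liminf(\Pi+\delta N)\ge\theta^3/3$ almost everywhere. Fatou's lemma and the limit $\delta\to0$ give $\liminf\int_{t_1}^t\Pi\ge\frac13\int_{t_1}^t\theta^3$. Insert this into \eqref{eq:budget}, and let $t_1\to0$.
\end{proof}

The next lemma gives the energy that must be dissipated in order to move a front. We write $g_\pm(t)=\gamma_\pm\rho_\pm(t)^\alpha$ for the depth of the tail at the front.

\begin{lemma}[Lower bound on the dissipation.]\label{lem:dissip}
The functions $\rho_\pm$ are locally absolutely continuous on $(0,t_*)$, and
$$
\frac{d\nu_\pm}{dt}\ge\frac16\,g_\pm^{2/3}\,(3\rho_\pm')^{5/3}\qquad\text{a.e.}
$$
\end{lemma}

\begin{proof}
Let $0<t_1<t_2<t_*$, and write $\rho_i=\rho_+(t_i)$ and $\gamma_i=g_+(t_i)>0$. Suppose that $\rho_1<\rho_2$, and choose
$$
\rho_1<a<b<\rho_2\,,\qquad0<\lambda_1<\lambda_2<\gamma_1\le\gamma_2<\Lambda\,.
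$$
By Lemma~\ref{lem:tails}, $K_\lambda(t_1)\le a+o(1)$ uniformly for $\lambda\le\lambda_2$. Since $\kappa_+(b,t_2)=0$, along a subsequence there are times $t'\le t_2$ with $\mu_+(b,t')\ge e^{-\lambda_1/(2\eps)}$. Then $K_\lambda(t')=b$ for all $\lambda\ge\lambda_1$, and $t'>t_1$ by Lemma~\ref{lem:tails}. Lemma~\ref{lem:speed} yields
$$
\int_{t_1}^{t_2}F(\lambda,t)^{6/5}\,dt\ge3(\lambda_2-\lambda)(b-a)-o(1)\,,
$$
uniformly for $\lambda\in[\lambda_1,\lambda_2]$. By H\"older's inequality,
\begin{equation}\label{eq:F2}
\int_{t_1}^{t_2}F(\lambda,t)^2\,dt\ge(t_2-t_1)^{-2/3}\bigl(3(\lambda_2-\lambda)(b-a)\bigr)^{5/3}-o(1)\,.
\end{equation}

We now use a Hardy inequality of Picone type. Expand $\int_{\lambda_1}^\Lambda\bigl(F_\lambda+\frac56\frac F{\Lambda-\lambda}\bigr)^2d\lambda\ge0$ and integrate the cross term by parts, using $F(\Lambda,t)=0$. The result is
$$
D_+\ge\frac4{25}\int_{\lambda_1}^\Lambda F_\lambda^2\,d\lambda
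\ge\frac1{45}\int_{\lambda_1}^\Lambda\frac{F^2}{(\Lambda-\lambda)^2}\,d\lambda+\frac2{15}\,\frac{F(\lambda_1,t)^2}{\Lambda-\lambda_1}\,.
$$
Integrate in time, insert \eqref{eq:F2}, and let $\eps\to0$ along the subsequence. Then let $(a,b,\lambda_1,\lambda_2,\Lambda)$ tend to $(\rho_1,\rho_2,0,\gamma_1,\gamma_2)$. We obtain
\begin{equation}\label{eq:nu}
\nu_+([t_1,t_2])\ge H(\gamma_1,\gamma_2)\,(t_2-t_1)^{-2/3}\bigl(3(\rho_2-\rho_1)\bigr)^{5/3}\,,
\end{equation}
where
$$
H(\gamma_1,\gamma_2)=\frac1{45}\int_0^{\gamma_1}\frac{(\gamma_1-\lambda)^{5/3}}{(\gamma_2-\lambda)^2}\,d\lambda+\frac{2\gamma_1^{5/3}}{15\gamma_2}\,.
$$
This is trivially true also when $\rho_1=\rho_2$. The function $H$ is positive and continuous for $0<\gamma_1\le\gamma_2$, and $H(g,g)=\frac16g^{2/3}$. On compact subsets of $(0,t_*)$ we therefore have
$$
\rho_2-\rho_1\le C(t_2-t_1)^{2/5}\nu_+([t_1,t_2])^{3/5}\,.
$$
Summing over disjoint intervals with H\"older's inequality shows that $\rho_+$ is locally absolutely continuous. Finally, divide \eqref{eq:nu} by $t_2-t_1$ and let the interval shrink to a point.
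\end{proof}

The two lemmas and the energy inequality can hold together only if Tanner's law is satisfied exactly.

\begin{theorem}[Large-time asymptotics.]\label{thm:main}
Let $u_0\in H^1(\RR)\cap L^1(\RR)$ be strictly positive, have mass $M$, and satisfy Eq.~\eqref{eq:tails}. For large $t$, define $R(t)$ by $R^7L(R)=M^3t$, and set
$$
c_\pm=\gamma_\pm^{-\frac1{1+\alpha}}\,,\qquad
\ell_\pm=c_\pm\left(\frac{72\,(7+\alpha)}{(c_++c_-)^6}\right)^{\frac1{7+\alpha}}\,.
$$
Then every strong solution of Eq.~\eqref{eq:PDE} with initial value $u_0$ satisfies
$$
\lim_{t\to\infty}\frac{R(t)}M\,u\bigl(R(t)x,t\bigr)=U(x):=\frac{6\,(x+\ell_-)_+(\ell_+-x)_+}{(\ell_++\ell_-)^3}
$$
in $L^1(\RR)$ and in $H^1_{loc}(\RR)$, hence also locally uniformly.
\end{theorem}

\begin{proof}
Consider the rescaled solutions $u^\eps$ along a subsequence chosen as in Section~\ref{sec:parabola}. By \eqref{eq:width}, $w$ is nondecreasing and $-(E^0)'=\frac12\theta^2w'$ almost everywhere. Let $V_\pm=\theta^3/(3g_\pm)$ be the speeds predicted by Tanner's law. Lemma~\ref{lem:dissip} says that
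$$
\frac{d\nu_\pm}{dt}\ge\frac{\theta^2}2\,(\rho_\pm')^{5/3}V_\pm^{-2/3}\,.
$$
By \eqref{eq:limit-energy} and Young's inequality,
$$
w'\ge\sum_\pm(\rho_\pm')^{5/3}V_\pm^{-2/3}
\ge\sum_\pm\Bigl(\frac53\rho_\pm'-\frac23V_\pm\Bigr)
=\sum_\pm\Bigl(\rho_\pm'+\frac23\,\frac{Y_\pm'}{g_\pm}\Bigr)\,.
$$
Integrate from $t_1$ to $t$. Since $0\le Y_\pm\le g_\pm\rho_\pm$ and $g_\pm$ is nondecreasing, an integration by parts gives
$$
\int_{t_1}^t\frac{Y_\pm'}{g_\pm}\ge\frac{Y_\pm(t)}{g_\pm(t)}-\rho_\pm(t_1)\,.
$$
Letting $t_1\to0$, we find
$$
w(t)\ge\rho_+(t)+\rho_-(t)+\frac23\sum_\pm\frac{Y_\pm(t)}{g_\pm(t)}\,.
$$
By \eqref{eq:width} and Lemma~\ref{lem:lower}, it follows that $Y_\pm=0$ and $w=\rho_++\rho_-$ almost everywhere. These identities hold everywhere, because $Y_\pm$ and $\rho_\pm$ are continuous and $w$ is monotone.

From $Y_+=Y_-=0$ we see that $\rho_\pm=c_\pm r$, where
$$
r^\alpha r'=\frac{\theta^3}3=\frac{72}{(c_++c_-)^6\,r^6}\,,\qquad r(0+)=0\,.
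$$
Thus $\rho_\pm(t)=\ell_\pm t^{1/(7+\alpha)}$.

Fix $t\in(0,t_*)$, and put $k=t^{1/(7+\alpha)}$. By the definition of $E^0$, $\limsup E(t)\le6w(t)^{-3}$. Every weak limit of $u^\eps(\cdot,t)$ in $H^1(-2,2)$ has mass one and vanishes outside the interval $[-k\ell_-,k\ell_+]$, whose length is $w(t)$. Among such functions the energy has the minimum value $6w(t)^{-3}$, attained only by $k^{-1}U(\cdot/k)$. Hence $u^\eps(\cdot,t)\to k^{-1}U(\cdot/k)$ strongly in $H^1(-2,2)$. The limit does not depend on the sequence, so the whole family converges as $R\to\infty$.

To return to the original variables, let $T$ be a large time, and choose $R=R(T/t)$ in \eqref{eq:scaling}. By the assumptions on $L$, the ratio $k_T=R(T)/R$ tends to $k$. Therefore
$$
\frac{R(T)}M\,u\bigl(R(T)x,T\bigr)=k_T\,u^\eps(k_Tx,t)\to U(x)\quad\text{in }H^1(-1/k,1/k)\,.
$$
Since $t$ can be taken arbitrarily small, the convergence holds in $H^1_{loc}(\RR)$. It holds in $L^1(\RR)$ because all these functions are nonnegative and have mass one.
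\end{proof}

\bigskip
{\bf Summary (Spreading over symmetric tails.)} \ {\em
Let $u_0\in H^1(\RR)$ be strictly positive, with finite mass $M$. Then Eq.~\eqref{eq:PDE} has a strong solution with initial value $u_0$. If $u_0(x)=|x|^{-\beta+o(1)}$ as $|x|\to\infty$, where $\beta>1$, set
$$
\rho(t)=\left(\frac{441\,M^3}{8(\beta-1)}\,\frac t{\log t}\right)^{1/7}\,.
$$
If instead $\log u_0(x)\sim-\gamma|x|^\alpha$, where $\alpha,\gamma>0$, set
$$
\rho(t)=\left(\frac{9(7+\alpha)M^3}{8\gamma}\,t\right)^{1/(7+\alpha)}\,.
$$
In both cases, every strong solution satisfies
$$
\lim_{t\to\infty}\rho(t)\,u\bigl(\rho(t)x,t\bigr)=\frac{3M}4\,(1-x^2)_+
$$
in $L^1(\RR)$ and in $H^1_{loc}(\RR)$.}

\end{document}
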